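# A graph on $\mathbb Z^2$ whose distances are Euclidean up to an additive constant

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct an unweighted graph with vertex set $\mathbb Z^2$ whose graph distance differs from the Euclidean distance by a bounded amount. This answers a question of Pach, Pollack and Spencer. No such graph is planar, but the same accuracy can be reached with real weights on the nearest-neighbor edges.

## 1. Introduction

In this paper $|\cdot|$ is the Euclidean norm, and $d_G(x,y)$ is the least number of edges in a path from $x$ to $y$ in a connected undirected graph $G$. We call $G$ *roughly isometric to the plane* if there are a constant $C$ and a map $f$ from its vertices to $\mathbb R^2$ such that every point lies within $C$ of the image and
$$\bigl|\,d_G(x,y)-|f(x)-f(y)|\,\bigr|\le C\quad\text{for all }x,y.\tag{1.1}$$

How accurately can a graph reproduce Euclidean distances? The starting point is the following result from 1990.

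**Theorem 1.1** (Pach, Pollack and Spencer [9]). *For every $\varepsilon>0$ there is a graph $G$ with vertex set $\mathbb Z^2$ such that $\bigl|d_G(x,y)-|x-y|\bigr|<\varepsilon|x-y|$ whenever $|x-y|$ is large enough.*

They asked whether the error can be bounded by a constant; see also Benjamini [1]. A periodic graph cannot achieve this, because its limit shape is a polygon. Later results have allowed real edge lengths. Häggström and Meester [8], with stationary first-passage percolation, and Radin and Sadun [10], with the pinwheel tiling, obtained error $o(|x-y|)$. The closest result known to us is due to Burago and Ivanov [2]. They obtained bounded error with a graph of bounded degree whose edge lengths are real numbers between two positive constants. Their construction depends on choosing these lengths from a continuum. We answer the original question, in which every edge has length one.

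**Theorem 1.2.** *There are a graph $G$ of bounded degree with vertex set $\mathbb Z^2$ and a constant $C$ such that*
$$\bigl|\,d_G(x,y)-|x-y|\,\bigr|\le C\quad\text{for all }x,y\in\mathbb Z^2.$$

Our construction resembles the scheme by which Damron and Hochman [5] obtained nonpolygonal limit shapes in i.i.d. first-passage percolation. They perturb the model infinitely many times. Each perturbation gives the limit shape a new feature, and is small enough to fit within a margin left by the earlier ones. Here the perturbations are sparser and sparser sets of new edges, and the margin at stage $k$ is a small toll $\eta_k$ charged for free movement at that stage. Each finite stage is periodic, and the disc appears only in the limit. Continuity of the limit shape, which suffices in [5], is replaced by an estimate with summable additive errors.

Hierarchies of fast routes also appear in [8] and [3]. The new difficulty is to fit infinitely many levels into bounded density while keeping all lengths integral. To do so we represent a *vertex* of one level by a parabolic *path* in the level below, and an edge by a single edge placed where two such paths cross.

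The graph in Theorem 1.2 is necessarily nonplanar.

**Theorem 1.3.** *No planar graph is roughly isometric to the plane.*

In particular, positive integer weights on the nearest-neighbor edges of $\mathbb Z^2$ cannot give bounded error. With real weights this is the "squishy grid problem" of Cai, Chen, Du, Filtser, Pettie and Skora [3], who obtained error $O(|x-y|^{8/9})$. Write $\tau(x,y)$ for the infimum of the total weights of nearest-neighbor paths from $x$ to $y$.

**Theorem 1.4.** *There are stationary ergodic weights $\tau_e\in(0,2)$ on the nearest-neighbor edges of $\mathbb Z^2$ and a deterministic constant $C$ such that, almost surely, $\bigl|\tau(x,y)-|x-y|\bigr|\le C$ for all $x,y$.*

The proof starts from a flat edge of the $\ell^1$ ball, where, as in [5], geodesics are oriented paths. The weights are not independent. We do not know whether Theorem 1.2 holds in dimensions three and higher.

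## 2. Background on steps and arcs

Let $L(v)=\sqrt{1+v^2}$, so that $0<L''\le1$ and $|L'''|\le1$. We work with points $y=(x,t,z)\in\mathbb R^3$, where $(x,t)$ is a position in the plane and $z$ records length traveled. A *step* is a pair $e=(y,y')$ with
$$y'-y=(v\ell,\ \ell,\ \ell L(v)+\xi),\qquad \ell>0.$$
We call $\ell$ its *duration*, $v=v(e)$ its *slope* and $\xi=\xi(e)$ its *excess*. A path of steps always follows them forward.

For a reference slope $w$, define the linear functional
$$W(x,t,z)=W_w(x,t,z)=z-\frac{wx+t}{L(w)}.$$
Along a step,
$$W(y')-W(y)=\xi+\ell D(v,w),\qquad D(v,w)=L(v)-L(w)-L'(w)(v-w).\tag{2.1}$$
Taylor's theorem gives
$$0\le D(v,w)\le\tfrac12(v-w)^2,\qquad D(v,w)=\tfrac12L''(w)(v-w)^2+O(|v-w|^3),\tag{2.2}$$
and $D(v,w)\ge (v-w)^2/300$ if $|v|,|w|\le5$. In Sections 2 and 3 all implied constants are absolute.

Fix $\ell,\delta>0$. The *arc* of a point $a=(x_a,t_a,z_a)$ is the curve
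$$\Gamma_a(t)=a+\int_{t_a}^t\Bigl(u_a(r),\ 1,\ L(u_a(r))-\frac{\delta^2}{24}L''(u_a(r))\Bigr)dr,\qquad u_a(t)=\frac{\delta(t-t_a)}{\ell}.$$
Its projection to the plane is a parabola, with slope $u_a(t)$ at time $t$. Put $P(\theta)=\theta^3/6-\theta/24$.

**Lemma 2.1.**

1. *Let $(a,b)$ be a step of duration $\ell$, slope $v$ and excess $\xi$. Define its* crossing time *$t^*$ by $u_a(t^*)=v+\delta/2$. Then $u_b(t^*)=v-\delta/2$ and*
$$\Gamma_b(t^*)-\Gamma_a(t^*)=(0,\,0,\,\xi+O(\ell\delta^3)).$$
2. *There is a number $\kappa=\kappa(w,\ell,\delta)$ such that, whenever $u_a(t)=w+\theta\delta$ with $|\theta|\le42$,*
$$W(\Gamma_a(t))=W(a)+\kappa+\ell\delta^2L''(w)P(\theta)+O(\ell\delta^3).$$

*Proof.* For (1), note that $u_b=u_a-\delta$. Hence $(\Gamma_a(t^*)-a)-(\Gamma_b(t^*)-b)$ equals
$$\frac\ell\delta\int_{v-\delta/2}^{v+\delta/2}\Bigl(u,\,1,\,L(u)-\frac{\delta^2}{24}L''(u)\Bigr)du=(v\ell,\ \ell,\ \ell L(v)+O(\ell\delta^3)).$$

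For (2), let $\kappa$ be the value of $W(\Gamma_a(t))-W(a)$ at $\theta=0$, which does not depend on $a$. The derivative of $W(\Gamma_a(t))$ in $t$ is
$$D(u_a,w)-\frac{\delta^2}{24}L''(u_a)=\delta^2L''(w)P'(\theta)+O(\delta^3).\tag{2.3}$$
Integrate, using $dt=\ell\,d\theta$. ∎

Since $P(\pm\frac12)=0$, the restriction of $P$ to $[-\frac12,\frac12]$ extends to a continuous $1$-periodic function $\bar P$. Both $\sup|\bar P|$ and the Lipschitz constant of $\bar P$ are at most $1/12$. Put $S=P-\bar P$. The next lemma will control the two ends of a journey along arcs.

**Lemma 2.2.** *Let $|\theta|,|\theta'|\le42$, and let $N\ge0$ be an integer with $\theta\le\theta'+N$. Suppose that*
$$\theta-n+\tfrac12\le\phi_n\le\theta'+N-n+\tfrac12\qquad(1\le n\le N).$$
*Let $J$ consist of the $n\in\{1,\dots,N\}$ with $n\le42$ or $n>N-42$. Then $S(\theta)-S(\theta')\le\frac12\sum_{n\in J}\phi_n^2$.*

*Proof.* For $n\in\mathbb Z$ put $\alpha_n=\theta-n+\frac12$ and $\beta_n=\theta'+N-n+\frac12$, so that $\alpha_n\le\beta_n$. Telescoping the identity $P(\phi+\frac12)-P(\phi-\frac12)=\phi^2/2$ gives
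$$2S(\theta)=\sum_{n\ge1}(\alpha_n)_+^2-\sum_{n\le0}(\alpha_n)_-^2,\qquad 2S(\theta')=\sum_{n>N}(\beta_n)_+^2-\sum_{n\le N}(\beta_n)_-^2.$$
Therefore $2S(\theta)-2S(\theta')\le\sum_{n=1}^N\bigl[(\alpha_n)_+^2+(\beta_n)_-^2\bigr]$. The $n$th term vanishes unless $n\in J$. It is at most $\phi_n^2$ because $\alpha_n\le\phi_n\le\beta_n$. ∎

## 3. Proof of Theorem 1.2

Fix a sufficiently large integer $\Lambda$. For $k\ge0$ set
$$\eta_k=\Lambda^{-k},\qquad s_k=\Lambda^{2k},\qquad \delta_k=\Lambda^{-3k-6},\qquad \ell_k=\Lambda^{5k+18}.$$
We shall use the relations
$$\ell_k\delta_{k+1}^2=\eta_k,\qquad s_{k+1}=\Lambda^{-7}\ell_k\delta_{k+1},\qquad s_{k+1}\delta_{k+1}\le\eta_{k+1},\qquad \ell_{k+1}\delta_{k+1}^3\le\eta_{k+1}.\tag{3.1}$$
Because $\Lambda$ is large, each error $O(\eta_{k+1})$ below is smaller than $\eta_k/10$.

The vertices of level $k$ are the points of
$$V_k=s_k\mathbb Z\times\ell_k\mathbb Z\times\eta_k\mathbb Z.$$
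Note that $z$ is an integer at level $0$. For $a\in V_{k+1}$, the arc $\Gamma_a$ and its slope $u_a$ are always taken with the parameters $\ell_{k+1},\delta_{k+1}$.

We first round these arcs into $V_k$. Let $a\in V_{k+1}$ and $t\in\ell_k\mathbb Z$, and write $\Gamma_a(t)=(x,t,z)$. Let $i,j\in\{0,\dots,\Lambda-1\}$ be the residues of $t_a/\ell_{k+1}$ and $z_a/\eta_{k+1}$ modulo $\Lambda$. Define $\sigma_a(t)=(x',t,z')\in V_k$ by
$$x'=s_{k+1}\Bigl\lfloor\frac{x}{s_{k+1}}\Bigr\rfloor+(\Lambda i+j)s_k,\qquad z'=\eta_k\Bigl\lfloor\frac{z+L'(u_a(t))(x'-x)}{\eta_k}\Bigr\rfloor.$$
Adding $(0,0,1)$ to $a$ adds $(0,0,1)$ to $\sigma_a(t)$.

**Claim 3.1.** *The rounding has the following properties.*

1. *$|x'-x|<s_{k+1}$.*
2. *If $|u_a(t)-w|\le42\delta_{k+1}$, then $W(\sigma_a(t))=W(\Gamma_a(t))-\rho+O(\eta_{k+1})$ for some $\rho\in[0,\eta_k)$.*
3. *If $\sigma_a(t)=\sigma_b(t)$ and $|u_a(t)-u_b(t)|<\Lambda\delta_{k+1}$, then $a=b$.*

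*Proof.* Part (1) holds because $0\le(\Lambda i+j)s_k<s_{k+1}$. For (2), let $\rho$ be the amount lost in rounding down to $z'$. Then
$$W(\sigma_a(t))-W(\Gamma_a(t))=-\rho+\bigl(L'(u_a(t))-L'(w)\bigr)(x'-x),$$
and (3.1) applies.

For (3), the number $x'$ determines $i$, $j$ and $\lfloor x/s_{k+1}\rfloor$. The hypothesis on slopes says that $|t_a-t_b|<\Lambda\ell_{k+1}$, so equality of the residues $i$ gives $t_a=t_b$. Thus $\Gamma_a(t)-\Gamma_b(t)=a-b$, and equality of the floors gives $x_a=x_b$. Equality of the residues $j$ gives $z_a-z_b\in\eta_k\mathbb Z$. The two rounded heights then differ by exactly $z_a-z_b$, which must be zero. ∎

For each $K\ge0$ we define sets $E_k^K$ of steps of duration $\ell_k$ between points of $V_k$, by downward induction on $k\le K$. The set $E_k^K$ consists of the following steps, the last two kinds being present only when $k<K$.

- *Toll steps:* all steps with $|v|\le3$ and $3\eta_k\le\xi\le9\eta_k$.
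- *Riding steps:* $(\sigma_a(t),\sigma_a(t+\ell_k))$, where $a\in V_{k+1}$, $t\in\ell_k\mathbb Z$ and $|u_a(t)|\le3$. The *nominal slope* is $u_a(t)$.
- *Transfer steps:* $(\sigma_a(t),\sigma_b(t+\ell_k))$, where $t\in\ell_k\mathbb Z$ and $(a,b)\in E_{k+1}^K$ has its crossing time in $[t,t+\ell_k)$. The *nominal slope* is the slope of $(a,b)$.

These sets increase with $K$ and are invariant under translation by $(0,0,1)$. Put $E_k=\bigcup_{K\ge k}E_k^K$.

**Claim 3.2.** *Let $e=(\sigma_a(t),\sigma_b(t+\ell_k))$ be a riding step (so $a=b$) or a transfer step. Then $u_a(t)$, $u_b(t+\ell_k)$ and $v(e)$ lie within $\delta_{k+1}$ of the nominal slope, and $|\xi(e)|\le2\eta_k$. Consequently every step in $E_k$ has*
$$|v|\le3+\sum_{j>k}\delta_j\le4,\qquad -2\eta_k\le\xi\le9\eta_k.$$

*Proof.* Fix $K$ and use downward induction on $k$. Let $w$ be the nominal slope. Travel from $\Gamma_a(t)$ to $\Gamma_b(t+\ell_k)$ along the arcs, switching at the crossing time if $a\ne b$. The slope stays within $(\frac12+\Lambda^{-5})\delta_{k+1}$ of $w$, and the switch does not change $x$. Rounding the endpoints changes the average slope by at most $2\Lambda^{-7}\delta_{k+1}$. This proves the assertions about slopes.

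By (2.2) and the left side of (2.3), motion along the arcs changes $W$ by an amount in $[-\eta_k/24,\eta_k/2]$. The switch contributes $O(\eta_{k+1})$, by Lemma 2.1(1) and induction. Rounding contributes at most $\eta_k+O(\eta_{k+1})$ in absolute value. By (2.1), we obtain $\xi(e)$ on subtracting $\ell_kD(v(e),w)\in[0,\eta_k/2]$. Thus $|\xi(e)|\le\frac{37}{24}\eta_k+O(\eta_{k+1})\le2\eta_k$. ∎

Individual steps can have negative excess. The main estimate says that these gains cannot accumulate.

**Proposition 3.1.** *Let $|w|\le5$ and $0\le k\le K$. There is a $\delta_{k+1}^2$-Lipschitz function $\Phi_k:\mathbb R\to\mathbb R$, with $|\Phi_k|\le\Lambda^5\eta_k$, such that $F_k(x,t,z)=W(x,t,z)-\Phi_k(t)$ satisfies*
$$F_k(y')-F_k(y)\ge-2\eta_k$$
*whenever a path in $E_k^K$ leads from $y$ to $y'$.*

*Proof.* For $k=K$ take $\Phi_K=0$. Suppose that the assertion holds for $k+1$. Abbreviate
$$\ell=\ell_{k+1},\qquad\delta=\delta_{k+1},\qquad\varepsilon=\ell\delta^2L''(w),\qquad t_0=w\ell/\delta,$$
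and define
$$\Phi_k(t)=\varepsilon\bar P\Bigl(\frac{t-t_0}{\ell}\Bigr)+\Phi_{k+1}(t-t_0).$$
Its absolute value is at most $(\Lambda^5/12+\Lambda^4)\eta_k$, and its Lipschitz constant is at most $\delta^2/12+\delta_{k+2}^2$. Both are within the required bounds.

Call a step of $E_k^K$ *near* if it is a riding or transfer step with $|v-w|\le40\delta$. By (2.1) and (3.1), every step increases $F_k$ by at least $\xi+\ell_kD(v,w)-\eta_k$. For a toll step this is at least $2\eta_k$. The same holds for every other step that is not near, since then $\xi\ge-2\eta_k$ and $\ell_kD(v,w)\ge1600\eta_k/300>5\eta_k$.

In any path, maximal runs of near steps are separated by steps that are not near. It therefore suffices to prove the inequality for a single run of near steps.

Fix a representation $(\sigma_a(t),\sigma_b(t+\ell_k))$ of each step in the run. By Claim 3.2, the arc slopes at both ends lie within $42\delta$ of $w$. Since $\Lambda>84$, Claim 3.1(3) shows that consecutive steps use the same arc at their common vertex. Hence the run goes from some $\sigma_{a_0}(t)$ to some $\sigma_{a_N}(t')$, and its transfer steps correspond to a path $a_0,\dots,a_N$ in $E_{k+1}^K$, possibly with $N=0$.

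Write $u_{a_0}(t)=w+\theta\delta$ and $u_{a_N}(t')=w+\theta'\delta$, and let $w+\phi_n\delta$ be the slope of $(a_{n-1},a_n)$. Then $|\theta|,|\theta'|,|\phi_n|\le42$. The crossing times occur in order within $[t,t']$, and slopes increase along arcs. Thus Lemma 2.1(1) gives
$$\theta\le\phi_1+\tfrac12,\qquad \phi_n-\tfrac12\le\phi_{n+1}+\tfrac12,\qquad \phi_N-\tfrac12\le\theta',$$
or $\theta\le\theta'$ if $N=0$. The hypotheses of Lemma 2.2 follow.

We have $t-t_0=t_{a_0}+\theta\ell$ and $t_{a_0}\in\ell\mathbb Z$. Therefore
$$\Phi_k(t)=\varepsilon\bar P(\theta)+\Phi_{k+1}(t_{a_0})+O(\eta_{k+1}).$$
Together with Lemma 2.1(2) and Claim 3.1(2), this yields
$$F_k(\sigma_{a_0}(t))=F_{k+1}(a_0)+\kappa+\varepsilon S(\theta)-\rho+O(\eta_{k+1}),\qquad 0\le\rho<\eta_k.$$
The analogous formula holds at the other end, with the same $\kappa$. So the run increases $F_k$ by at least
$$F_{k+1}(a_N)-F_{k+1}(a_0)-\varepsilon\bigl(S(\theta)-S(\theta')\bigr)-\eta_k-O(\eta_{k+1}).\tag{3.2}$$

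Let $J$ be as in Lemma 2.2, so that $|J|\le84$. For $n\in J$, equations (2.1), (2.2) and (3.1), Claim 3.2 and the Lipschitz bound on $\Phi_{k+1}$ give
$$F_{k+1}(a_n)-F_{k+1}(a_{n-1})\ge\tfrac12\varepsilon\phi_n^2-O(\eta_{k+1}).$$
The remaining indices form an interval. By induction, they contribute at least $-2\eta_{k+1}$ in total. Lemma 2.2 now shows that (3.2) is at least $-\eta_k-O(\eta_{k+1})\ge-2\eta_k$. ∎

A finite path in $E_0$ lies in some $E_0^K$. Hence, for every such path from $y$ to $y'$ and every $|w|\le5$,
$$W_w(y')-W_w(y)\ge-3\Lambda^5.\tag{3.3}$$

Next we construct efficient paths of arbitrary length. Fix $|w|\le1$ and put $X(x,t,z)=x-wt$.

**Proposition 3.2.** *For all $k,N\ge0$ and $y\in V_k$, there is a path of $N$ steps in $E_k$ from $y$ to some $y'$, with all slopes within $2\delta_{k+1}$ of $w$, such that*
$$|X(y')-X(y)|\le s_k,\qquad W(y')-W(y)\le\Lambda^6\eta_k.$$

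*Proof.* Consider a point of $V_k$ at which $|X-X(y)|\le3s_{k+1}$. It has a toll step of excess at most $4\eta_k$ to a point at which $|X-X(y)|\le s_k$. The slope of this step is within $4s_{k+1}/\ell_k\le\delta_{k+1}$ of $w$, so the step increases $W$ by at most $5\eta_k$. Call such a step *ordinary*.

We use induction on $N$, for all $k$ simultaneously. If $N\le2\Lambda^5$, ordinary steps suffice. Otherwise write $\ell=\ell_{k+1}$ and $\delta=\delta_{k+1}$, and let $t_y$ be the time coordinate of $y$. Choose $t_1\in\ell_k\mathbb Z\cap(t_y,t_y+\ell]$ and the time coordinate of a point $a_0\in V_{k+1}$ so that
$$|u_{a_0}(t_1)-w|\le\delta/4.$$
Take ordinary steps from $y$ to a point $y_1$ at time $t_1-\ell_k$. Choose the $x$-coordinate and then the $z$-coordinate of $a_0$ so that
$$|X(\Gamma_{a_0}(t_1))-X(y)|\le s_{k+1},\qquad 6\eta_k\le W(\Gamma_{a_0}(t_1))-W(y_1)\le7\eta_k.$$
By Claim 3.1, the step from $y_1$ to $\sigma_{a_0}(t_1)$ has slope within $\delta$ of $w$ and increases $W$ by an amount in $[4\eta_k,8\eta_k]$. By (2.1), it is a toll step.

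Let $N'$ be the largest integer with $t_2:=t_1+N'\ell<t_y+N\ell_k$. Then $0\le N'<N$, so induction supplies a path $a_0,\dots,a_{N'}$ in $E_{k+1}$. Its slopes are within $2\Lambda^{-3}\delta$ of $w$. Hence its $n$th crossing time is within $\ell/3$ of $t_1+(n-\frac12)\ell$. The crossing times thus lie in $(t_1,t_2)$, in order and more than $\ell_k$ apart.

We can therefore go from $\sigma_{a_0}(t_1)$ to $y_2=\sigma_{a_{N'}}(t_2)$ by riding these arcs and transferring at the crossings. All nominal slopes are within $\delta$ of $w$, so all actual slopes are within $2\delta$ of $w$. Since
$$\Gamma_{a_{N'}}(t_2)-\Gamma_{a_0}(t_1)=a_{N'}-a_0,$$
Claim 3.1 gives $|X(y_2)-X(y)|\le3s_{k+1}$ and $W(y_2)-W(y_1)\le8\eta_k+\Lambda^6\eta_{k+1}$.

Finish with ordinary steps, of which at least one and at most $\Lambda^5$ remain. The total increase of $W$ is at most $(11\Lambda^5+8)\eta_k\le\Lambda^6\eta_k$. ∎

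It remains to turn $E_0$ into an undirected graph. Let $H$ be the multigraph on $\mathbb Z\times\ell_0\mathbb Z$ with one undirected edge for each orbit of steps in $E_0$ under translation by $(0,0,1)$. The length of the edge is the increment of $z$. By Claim 3.2, the lengths are bounded positive integers and the degrees are bounded.

**Claim 3.3.** *Every walk in $H$ from $y$ to $y'$ has length at least $|y'-y|-3\Lambda^5$.*

*Proof.* We may assume that $y\ne y'$. Let $p=(p_1,p_2)$ be the unit vector along $y'-y$. After reversing the walk if necessary, $p_2\ge0$. Define the *surplus* of a traversed edge as its length minus the inner product of its displacement with $p$. We must show that the total surplus is at least $-3\Lambda^5$.

Every edge makes an angle of at least $\arctan\frac14$ with the $x$-axis. Suppose that the edge is traversed downward, or that $|p_1|>5p_2$. Then its angle with $p$ is at least $\arctan\frac14-\arctan\frac15$. Its surplus is therefore at least $c\ell_0-2\ge3\Lambda^5$, where $c>0$ is absolute. This settles the case $|p_1|>5p_2$.

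Otherwise $p=(w,1)/L(w)$ with $|w|\le5$. Each maximal upward stretch of the walk lifts to a path in $E_0$, and so has surplus at least $-3\Lambda^5$ by (3.3). Consecutive stretches are separated by a downward edge, whose surplus is at least $3\Lambda^5$. ∎

To cover all directions we overlay two networks and join them by expensive edges, as Burago and Ivanov do in [2]. Let $H'$ be the image of $H$ under exchange of the coordinates. Take the disjoint union of $H$ and $H'$. Join any two vertices whose positions are within $3\ell_0$ of each other by an edge of length $3\ell_0+3\Lambda^5$, and call the result $H^*$.

Each joining edge exceeds its Euclidean length by at least $3\Lambda^5$, so Claim 3.3 also holds in $H^*$. For an upper bound, by symmetry consider vertices with $y'-y=(wT,T)$, where $T\ge0$ and $|w|\le1$. Move from $y$ to a vertex of $H$ within $\ell_0$ of it. Then follow the path from Proposition 3.2 with $k=0$ and $N=\lfloor T/\ell_0\rfloor$. That path has length at most the Euclidean distance between its ends plus $\Lambda^6$, and it ends within $3\ell_0$ of $y'$. Thus distances in $H^*$ differ from Euclidean distances by a bounded amount.

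Finally, multiply all positions and lengths by an integer $Q$, and subdivide every edge into edges of length one. Associate each new vertex with the position of one endpoint of its edge. Each position $Qy$, $y\in\mathbb Z^2$, is then associated with at most $C_0Q$ vertices, old and new, where $C_0$ does not depend on $Q$. Take $Q\ge C_0$ and identify these vertices with distinct points of $Qy+\{0,\dots,Q-1\}^2$. Attach each unused point of $\mathbb Z^2$ as a leaf to a nearest used point.

The resulting graph $G$ has vertex set $\mathbb Z^2$ and bounded degree. Every vertex is within bounded graph distance and bounded Euclidean distance of a single vertex coming from $H^*$. Distances between the latter vertices are $Q$ times their distances in $H^*$. Theorem 1.2 follows. ∎

## 4. Proof of Theorem 1.3

We combine the Monge inequality for distances in planar graphs (see, for example, [6]) with the following theorem. Discrepancy was used in a similar spirit for digital rays in [4].

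**Theorem 4.1** (Schmidt [11]). *There is $c>0$ such that, for any $N\ge2$ points in $[0,1)^2$, the number of points in some rectangle $[0,x)\times[0,y)\subseteq[0,1)^2$ differs from $Nxy$ by at least $c\log N$.*

Suppose that a planar graph $G$ is roughly isometric to the plane, with map $f$ and integer constant $C\ge1$. For a polygonal curve $\Gamma$, take the vertices mapped within $C$ of $\Gamma$, and let $\mathcal N(\Gamma)$ be their $2C$-neighborhood in $G$. This set is mapped within $4C$ of $\Gamma$. It is connected, because vertices whose images are at most $3C$ apart are joined by a path of length at most $4C$. Intersecting curves give intersecting sets, and curves more than $8C$ apart give disjoint sets.

Put $h=100C$. For a large integer $M$, let $n=(hM)^3$ and $s=(hM)^2$. For $0\le i,j\le s/h$, set $a_i=(ih,0)$ and $b_j=(jh,n)$. Choose vertices $\hat a_i,\hat b_j$ mapped within $C$ of these points, and write $d_{ij}=d_G(\hat a_i,\hat b_j)$.

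**Claim 4.1.** *If $i<i'$ and $j<j'$, then $d_{ij'}+d_{i'j}\ge d_{ij}+d_{i'j'}$.*

*Proof.* Let $\gamma$ be a geodesic from $\hat a_i$ to $\hat b_{j'}$, and let $\gamma'$ be one from $\hat a_{i'}$ to $\hat b_j$. If they share a vertex, exchanging their tails proves the claim. Suppose that they are disjoint. We shall find a $K_5$ minor.

Draw vertical segments down from $a_i,a_{i'}$ and up from $b_j,b_{j'}$ to the boundary of $[-3n,4n]^2$. Call them $R_1,\dots,R_4$, and let $R_5$ be the boundary of $[-4n,5n]^2$. The five sets $\mathcal N(R_r)$ are connected and disjoint.

By (1.1), the image $q$ of any vertex of $\gamma$ satisfies
$$|q-a_i|+|q-b_{j'}|-|a_i-b_{j'}|\le7C.\tag{4.1}$$
For large $M$ this places $q$ within $n/2$ of $[0,n]^2$. If instead $q$ lies on the segment below $a_{i'}$, then $|q-a_i|\ge h$, and $q-a_i$ makes an angle of at least $\pi/4$ with $b_{j'}-a_i$. The left side of (4.1) is then at least $h(1-\cos\frac\pi4)>25C$. It is a $2$-Lipschitz function of $q$, so $\gamma$ avoids the set $\mathcal N$ of this segment. The same reasoning applies to the segment above $b_j$, and to $\gamma'$.

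Thus $\gamma$ and $\gamma'$ connect the two diagonal pairs among our five sets and avoid the others. Connect the other eight pairs by applying $\mathcal N$ to these curves:

- the horizontal segment at height $-n$ joining the lower pair, and the one at height $2n$ joining the upper pair;
- the arc of $\partial[-2n,3n]^2$ joining the left pair around the left side, and the arc joining the right pair around the right side;
- the four vertical continuations of $R_1,\dots,R_4$ to $R_5$.

The ten connecting sets are connected and pairwise disjoint, and each meets exactly the two intended sets $\mathcal N(R_r)$. They give a $K_5$ minor, contradicting planarity. ∎

By the claim, for $1\le i,j\le s/h$ the numbers
$$\nu_{ij}=d_{i-1,j}+d_{i,j-1}-d_{i-1,j-1}-d_{ij}$$
are nonnegative integers. Place $\nu_{ij}$ distinct points in the cell $[(i-1)h,ih)\times[(j-1)h,jh)$. Since $s^4/n^3\le1$, equation (1.1) gives
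$$d_{ij}=n+\frac{(ih-jh)^2}{2n}+O(C).$$
For $x=ih$ and $y=jh$, the number of points in $[0,x)\times[0,y)$ is therefore
$$d_{i0}+d_{0j}-d_{00}-d_{ij}=\frac{xy}{n}+O(C).$$
By monotonicity, and because $hs/n\le1$, the same estimate holds for all $x,y\in[0,s]$. In particular, there are $N=hM+O(C)$ points in total, and each such rectangle contains $Nxy/s^2+O(C)$ of them. After rescaling, this contradicts Theorem 4.1 as $M\to\infty$. ∎

## 5. Proof of Theorem 1.4

Let $\alpha=\sqrt2$, and write $\|\cdot\|$ for distance to the nearest integer. We need a standard estimate for sums along a rotation. The use of such an estimate to choose lengths in a layered graph is due to Burago and Ivanov [2].

**Lemma 5.1.** *Let $\psi$ be a Lipschitz function on $\mathbb R/\mathbb Z$ whose derivative has total variation $V$. Uniformly in $\omega$ and $n$,*
$$\sum_{i=0}^{n-1}\psi(\omega+i\alpha)=n\int\psi+O(V).$$

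*Proof.* For $m\neq0$ the $m$th Fourier coefficient is $O(V/m^2)$. Summing geometric series bounds the error by $O(V)\sum_{m\ge1}m^{-2}\|m\alpha\|^{-1}$. Since $\|m\alpha\|\ge c/m$, the points $m\alpha$ with $0\le m\le2^{j+1}$ are $c2^{-j-1}$-separated modulo one. The terms with $2^j\le m<2^{j+1}$ therefore contribute $O((j+1)2^{-j})$, which is summable. ∎

For $s\in[0,1]$ put $R(s)=\sqrt{s^2+(1-s)^2}$ and $\varphi(s)=R'(s)/2$. The function $\varphi$ is smooth, increases strictly from $-\frac12$ to $\frac12$, and has integral zero. Let $\omega_1,\omega_2$ be independent and uniform on $\mathbb R/\mathbb Z$, and set
$$f_i=\varphi(2\|\omega_1+i\alpha\|),\qquad g_j=\varphi(2\|\omega_2+j\alpha\|).$$
For an edge $e$, let $i$ and $j$ be the smaller values of $x_1+x_2$ and of $x_1-x_2$, respectively, at its endpoints. Define
$$\tau_e=\begin{cases}1+f_i+g_j,&e\text{ horizontal},\\ 1-f_i-g_j,&e\text{ vertical}.\end{cases}$$
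Almost surely all weights lie in $(0,2)$. The two unit translations shift $(\omega_1,\omega_2)$ by $(\alpha,\alpha)$ and $(\alpha,-\alpha)$, so the weights are stationary and ergodic. The signs are chosen so that the terms $g_j$ telescope along up-right paths, and the terms $f_i$ along down-right paths.

Reflection in the horizontal axis exchanges $f$ and $g$. It thus suffices to estimate $\tau(x,y)$, uniformly in $\omega_1,\omega_2$, when $y-x=(a,b)$ with $a,b\ge0$ and $n=a+b\ge1$.

For $|r|\le\frac12$ choose functions $A_r,B$ on $\mathbb Z$ with increments $A_r(i+1)-A_r(i)=1-|f_i-r|$ and $B(j+1)-B(j)=g_j$. Put
$$U_r(x)=A_r(x_1+x_2)+B(x_1-x_2)+r(x_1-x_2).$$

**Claim 5.1.** $\tau(x,y)=\max_{|r|\le1/2}\bigl(U_r(y)-U_r(x)\bigr)$.

*Proof.* Let $\Delta$ be the increment of $U_r$ along an edge $e$, oriented right or up. For a horizontal edge,
$$\tau_e-\Delta=2(f_i-r)_+,\qquad \tau_e+\Delta=2\bigl(1+g_j+\min(f_i,r)\bigr).$$
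For a vertical edge,
$$\tau_e-\Delta=2(r-f_i)_+,\qquad \tau_e+\Delta=2\bigl(1-g_j-\max(f_i,r)\bigr).$$
All four quantities are nonnegative. Hence $|\Delta|\le\tau_e$, and $\tau(x,y)\ge U_r(y)-U_r(x)$.

Every up-right path from $x$ to $y$ uses the same $n$ indices $i$, once each. Take horizontal steps at $a$ indices with the smallest values of $f_i$, and vertical steps at the others. Choose $r$ between the two groups of values. Then $\tau_e=\Delta$ on every edge of this path, which gives equality. ∎

The function $\omega\mapsto|\varphi(2\|\omega\|)-r|$ is continuous and has at most four smooth pieces, with first and second derivatives bounded uniformly in $r$. Apply Lemma 5.1 to this function and to $\omega\mapsto\varphi(2\|\omega\|)$. With $s=a/n$, we obtain
$$U_r(y)-U_r(x)=n\Bigl(1-\int_0^1|\varphi-r|+r(2s-1)\Bigr)+O(1),$$
uniformly in $r$. Moreover,
$$\int_0^1|\varphi-r|\ge\int_0^s(r-\varphi)+\int_s^1(\varphi-r)=r(2s-1)+1-R(s),$$
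with equality at $r=\varphi(s)$. Claim 5.1 now gives $\tau(x,y)=nR(s)+O(1)=|x-y|+O(1)$. ∎
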